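# Every topological Anosov flow in dimension three is orbit equivalent to a smooth Anosov flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every topological Anosov flow on a closed 3-manifold is orbit equivalent to a $C^\infty$ Anosov flow, and we prove the analogous statement for pseudo-Anosov flows. Both were known only for transitive flows. Using a Markov partition, we code leaves by itineraries of strips in the universal cover. We use the codes to construct an invariant $C^1$ structure on the orbit space.

## 1. Introduction

Throughout, $M$ is a closed connected smooth 3-manifold. Orbit equivalences preserve the direction of orbits.

Many constructions, such as Fried surgery or the reconstruction of a flow from a group action, produce only *topological* Anosov flows. It is a long-standing question whether every such flow is orbit equivalent to a smooth Anosov flow [BM, §1.1.1]. The best previous results are the following.

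* Shannon [Sh] answered the question positively for **transitive** topological Anosov flows.
* Agol and Tsang [AT, Theorem 5.11] extended his result to **transitive** pseudo-Anosov flows.

These proofs use Birkhoff sections, which do not exist for non-transitive flows. The general case is recorded as open in the monograph of Barthelmé and Mann [BM, §§1.1.1–1.1.2], and by Béguin and Iakovoglou in July 2026 [BI, §1]. We remove the transitivity hypothesis.

**Theorem A.** *Every topological Anosov flow on $M$ is orbit equivalent to a $C^\infty$ Anosov flow, by a homeomorphism arbitrarily close to the identity.*

To treat singular orbits we fix a local model. Let $\Delta_n$, $n\ge3$, be the cone made of $2n$ Euclidean quadrants glued cyclically, alternately along horizontal and vertical sides. Away from the vertex it has flat coordinates $x,y$, defined up to sign. Let $\varrho$ be an isometry of $\Delta_n$ preserving $|x|$ and $|y|$, and let $\ell>0$. The *model* is the quotient of $\Delta_n\times\mathbb R$ by $(z,\theta)\mapsto(\varrho z,\theta+\ell)$, with vector field and metric
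$$-x\,\partial_x+y\,\partial_y+\partial_\theta,\qquad dx^2+dy^2+d\theta^2 .$$

Let $\Gamma$ be a finite union of periodic orbits of a flow, and put $M^*=M\setminus\Gamma$. The flow is *standard near $\Gamma$* if a neighbourhood of each of these orbits is identified with a neighbourhood of the core of a model, by a flow-preserving homeomorphism that is a $C^\infty$ diffeomorphism off $\Gamma$. A Riemannian metric on $M^*$ is *admissible* if it is the model metric near $\Gamma$.

A *smooth pseudo-Anosov flow* is a flow that is standard near $\Gamma$, is generated on $M^*$ by a nowhere vanishing $C^\infty$ vector field $Y$, and preserves a continuous splitting $TM^*=E^s\oplus\mathbb RY\oplus E^u$ that is uniformly hyperbolic for an admissible metric.

**Theorem B.** *Every topological pseudo-Anosov flow on $M$ is orbit equivalent to a smooth pseudo-Anosov flow with the same singular orbits, by a homeomorphism arbitrarily close to the identity. Equivalently, this holds for every expansive flow on $M$ without fixed points.*

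Theorem A is the case $\Gamma=\emptyset$.

Conventions at singular orbits vary in the literature. Our charts linearize the vector field exactly. We do not ask that they also straighten the invariant foliations, which would force these to be $C^\infty$ near $\Gamma$. The $C^1$ model of Proposition 5.1 does have straightened foliations.

Combining Theorem A with the realization theorem of [BI] gives the following.

**Corollary C.** *Every orientation-preserving strong Markovian action on a non-singular bifoliated plane is the orbit space action of a $C^\infty$ Anosov flow.*

### Method and credits

Béguin and Yu [BY] code stable leaves in the universal cover by their itineraries through strips, setting aside an exceptional family of leaves. They do the same for unstable leaves, extend the resulting maps across the exceptional leaves, and mate the two in the orbit space. Their purpose is to compare two given smooth flows.

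We use the coding given by a Markov partition to construct coordinates, working in the universal cover and setting aside exceptional leaves as in [BY]. A measure on the space of codes gives a coordinate transverse to the stable foliation. Two codes of a non-exceptional leaf have a common tail, and this makes the changes of coordinates $C^1$.

Prescribing a smooth structure by transverse measures is an idea of Cawley [Ca], developed for flows by Asaoka [As]; see also [GS]. Those works start from a smooth transitive system. Two further problems arise here.

1. A continuous flow comes with no Hölder structure. In §3 we construct usable potentials from Frink's metrization lemma, in the spirit of Fathi [Fa].
2. Without transitivity, the measure associated with a potential need not have full support. In §4 we choose a potential with pressure zero on every attracting piece and negative pressure on all other pieces, even though pieces may touch.

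Section 5 builds a $C^1$ model. Section 6 passes to $C^\infty$ by adapting Moser's proof of structural stability [Mos] to singular orbits; compare [GK] for surface maps.

## 2. Background

We use the definition of [BM, §1.1.2]. A continuous flow $\varphi$ is *topological pseudo-Anosov* if the following hold.

1. It has two topologically transverse foliations, called stable and unstable, whose leaves are unions of orbits and intersect along orbits. They may have $n$-prong singularities, $n\geq3$, along a finite union $\Gamma$ of periodic orbits.
2. For every small $\varepsilon>0$ there is $\delta>0$ such that, if $q$ is in the $\delta$-local stable leaf of $p$, then their forward orbits are, after reparametrization, $\varepsilon$-close and asymptotic.
3. Distinct local orbits in a local stable leaf separate by a definite distance in the past, under any reparametrization.

Conditions 2 and 3 are also required for unstable leaves, with time reversed. The flow is *topological Anosov* if $\Gamma=\emptyset$.

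Fix such a flow. Let $G=\pi_1(M)$, and lift $\varphi$ and a Riemannian distance $d$ to the universal cover $\widetilde M$. We use three known facts, none of which needs transitivity.

**(E) Expansivity** [BM, Chapter 1; I2, Proposition 2.22]. For every $\varepsilon>0$ there is $\delta>0$ with the following property in $M$. If $d(\varphi_tp,\varphi_{\sigma(t)}q)\le\delta$ for all $t$, for an increasing homeomorphism $\sigma$ of $\mathbb R$ fixing $0$, then $q=\varphi_tp$ with $|t|\le\varepsilon$. This property is invariant under orbit equivalence [BW]. Conversely, expansive flows without fixed points on $M$ are topological pseudo-Anosov [IM, Pa].

**(O) The orbit space** (Barbot, Fenley, Fenley–Mosher; see [BM, Chapter 1] or [I2, §2] for this generality). There is an identification $\widetilde M=\mathcal O\times\mathbb R$, with $\mathcal O$ a plane, in which $\varphi_s(z,t)=(z,t+s)$. The foliations descend to transverse singular foliations of $\mathcal O$. A stable leaf and an unstable leaf of $\mathcal O$ meet in at most one point.

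**(M) Markov partitions** (Iakovoglou [I1]; see also [MT, §3.4]). There are finitely many disjoint transverse rectangles $R_k\subset M$, $k\in V$, whose horizontal segments lie in stable leaves and whose vertical segments lie in unstable leaves, with the following properties. There is a finite directed graph with vertex set $V$. Each edge $e:k\to l$ has a horizontal subrectangle $S_e\subset R_k$, called a *strip*, a vertical subrectangle $S'_e\subset R_l$, and a continuous function $r_e:S_e\to(0,\infty)$, such that:

* $P_e(z)=\varphi_{r_e(z)}z$ is a homeomorphism $S_e\to S'_e$ preserving horizontal and vertical segments, and on $\operatorname{int}S_e$ it is the first return map to $\bigcup R_k$;
* the $S_e$ cover the rectangles and have disjoint interiors, and so do the $S'_e$;
* the *boxes* $\{\varphi_tz:z\in S_e,\ 0\le t\le r_e(z)\}$ cover $M$.

Let $r_{\min}>0$ and $r_{\max}$ be the extreme values of the $r_e$.

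Write $o(p)\in\mathcal O$ for the orbit of $p\in\widetilde M$, and $d(p,z)$ for the distance from $p$ to an orbit $z\in\mathcal O$.

**Lemma 2.1.** *There is $\delta_0>0$ such that the following hold in $\widetilde M$.*

*(a) Suppose $d(p,q)\le\delta_0$, $d(\varphi_tp,\varphi_sq)\le\delta_0$, and $d(\varphi_up,o(q))\le\delta_0$ for all $u$ between $0$ and $t$. Then $|s-t|\le(|t|+1)/10$.*

*(b) For every $\varepsilon>0$ there is $T$ such that, if $d(\varphi_up,z)\le\delta_0$ for all $|u|\le T$, then $d(p,z)<\varepsilon$.*

*Proof.* Fix a small $\eta\le1/10$. By (O) and compactness of $M$, if $d(p,\varphi_rp)$ is small enough then $|r|\le\eta$. By uniform continuity, for small $\delta_0$ the first two inequalities of (a) therefore give $|s-t|\le\eta$ whenever $|t|\le1$. Cutting the time interval into at most $|t|+1$ such steps proves (a).

Suppose $d(\varphi_up,z)\le\delta_0$ for all $u\in\mathbb R$. Choose $q\in z$ and times $s_n$, with $s_0=0$, such that $d(\varphi_np,\varphi_{s_n}q)\le\delta_0$ for all $n\in\mathbb Z$. Then $|s_{n+1}-s_n-1|\le\eta$. Linear interpolation gives a reparametrization under which the two orbits are uniformly close. If $\eta$ and $\delta_0$ are small enough, (E) gives $z=o(p)$.

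If (b) failed, we could translate a sequence of counterexamples into a compact set and pass to a limit. This would contradict the previous paragraph. ∎

## 3. Potentials and their cocycles

Let $D\subset\mathcal O$ be a compact disc, let $c\in\mathbb R$, and write $\hat z=(z,c)$ for $z\in D$. Define
$$U_T=\{(z,z')\in D^2:\ d(\varphi_t\hat z,z')\le\delta_0\text{ and }d(\varphi_t\hat z',z)\le\delta_0\text{ for all }|t|\le T\}.$$
These are closed symmetric neighbourhoods of the diagonal, and they decrease to the diagonal. Put $\beta=\log2/\log(3/2)>1$.

**Lemma 3.1.** *There is a metric $\rho$ inducing the topology of $D$ such that $\rho=O(T^{-\beta})$ on $U_T$.*

*Proof.* We first show that $U_{3T/2}\circ U_{3T/2}\circ U_{3T/2}\subset U_T$ for large $T$. Let $(z_{i-1},z_i)\in U_{3T/2}$ for $i=1,2,3$. For large $T$ we have $d(\hat z_{i-1},\hat z_i)\le\delta_0$. Let $T_*$ be given by Lemma 2.1(b) for $\varepsilon=\delta_0/3$.

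Given $|t_0|\le T$, Lemma 2.1 successively provides $t_1,t_2,t_3$ with
$$d(\varphi_{t_{i-1}}\hat z_{i-1},\varphi_{t_i}\hat z_i)\le\delta_0/3,\qquad |t_i|\le1.1|t_{i-1}|+0.1 .$$
Each step is allowed because $1.21T+1+T_*\le3T/2$ for large $T$. Thus $d(\varphi_{t_0}\hat z_0,z_3)\le\delta_0$, and the inclusion follows by symmetry.

Set $W_0=D^2$ and $W_n=U_{(3/2)^nT_0}$ for $n\geq1$, with $T_0$ large. These are symmetric relations containing the diagonal, and $W_{n+1}\circ W_{n+1}\circ W_{n+1}\subset W_n$. Frink's metrization lemma [Ke, Lemma 6.12] gives a pseudometric with $W_n\subset\{\rho<2^{-n}\}\subset W_{n-1}$ for $n\ge1$. It has the required properties. ∎

A *bump* is a function $f(z,t)=a(z)\kappa(t)$ on $\widetilde M$, where:

* $a\ge0$ is continuous, compactly supported, and constant near each singular point of $\mathcal O$;
* $\kappa\ge0$ is continuous, its support is an interval $[c,c']$, and $\int\kappa=1$.

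The bump is *tame* if $a$ is supported in the interior of a disc $D$ and is Lipschitz for the metric $\rho$ associated with $(D,c)$. The *periodization* $\sum_{g\in G}f\circ g$ of a bump is a continuous function on $M$. Let $\mathcal T$ be the set of finite sums of periodizations of tame bumps.

At any point there are tame bumps that are positive there and have arbitrarily small support. Hence:

$$\text{for $K\subset W\subset M$, $K$ compact, $W$ open, some $F\in\mathcal T$ is positive on $K$ and supported in $W$.}\tag{1}$$

**Lemma 3.2.** *For each $F\in\mathcal T$ there is a $G$-invariant function $b(p,q)$, defined when $p,q$ lie in the same stable leaf of $\widetilde M$, such that*
$$b(p,q)+b(q,q')=b(p,q'),\qquad b(p,\varphi_tp)=\int_0^tF(\varphi_up)\,du .$$
*Moreover, consider a continuous family of paths, each in a stable leaf, with compact parameter space. Then the value of $b$ on the endpoints depends continuously on the parameter.*

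*Proof.* We may assume that $F$ is the periodization of one tame bump $f$. The function $H(p)=\int_0^\infty f(\varphi_tp)\,dt$ is continuous. Set
$$b(p,q)=\sum_{g\in G}\big(H(gp)-H(gq)\big).$$
Invariance and the two identities follow once the series converges absolutely.

Call $(p,q)$ *near* if $d(p,q)\le\delta_0$ and the forward orbit of each point stays within $\delta_0$ of the orbit of the other. By condition 2 of §2, a path of sufficiently small diameter in a stable leaf has near endpoints. After subdividing paths, it suffices to prove absolute and locally uniform convergence on near pairs.

Let $(p,q)$ be near, and suppose the term indexed by $g$ is nonzero. After possibly exchanging $p$ and $q$, we have $\varphi_t(gp)=\hat z$ for some $z\in\operatorname{supp}a$ and $t\ge c-c'$. By proper discontinuity, the number of $g$ for which this happens with $t$ in a given unit interval is bounded, independently of $p$ and of the interval.

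Suppose $t$ is large, and put $z'=o(gq)$. By Lemma 2.1(b), $d(\hat z,z')$ is small. So $z'\in D$ and $d(\hat z,\hat z')\le\delta_0$. By Lemma 2.1(a), $\hat z'=\varphi_s(gq)$ with $s\ge t/2$. Therefore $(z,z')\in U_{t/2}$, and
$$|H(gp)-H(gq)|=|a(z)-a(z')|=O(t^{-\beta}).$$
The terms with $t\ge n$ thus contribute $O(n^{1-\beta})$, uniformly. When $p,q$ range over a compact set, all other nonzero terms are indexed by a fixed finite subset of $G$. ∎

## 4. Transverse measures from the coding

### 4.1. Codes of leaves

Lift the Markov partition to $\widetilde M$. By (O), a stable leaf meets a lifted rectangle in at most one horizontal segment.

A *word* is a sequence $(S_0,S_1,\dots)$ of lifted strips such that $S_{n+1}$ lies in the rectangle containing the image of $S_n$. An orbit *follows* the word if it contains points $z_n\in S_n$ such that the map attached to $S_n$ sends $z_n$ to $z_{n+1}$.

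Let $\Omega$ be the compact space of forward infinite paths in the graph, and let $\Omega_k$ be the set of those starting at $k$. A word projects to a path in $\Omega$. It is determined by this path and its initial lifted rectangle.

**Lemma 4.1.** *(a) The points $z_0\in S_0$ whose orbits follow a given word form a single horizontal segment. We call the word a* code *of the stable leaf containing this segment.*

*(b) Suppose a stable leaf $L\subset\widetilde M$ has a code whose path is not eventually periodic. Then $L$ is non-singular, and any two codes of $L$ agree after deleting an initial part of each.*

*Proof.* (a) The set is a nested intersection of horizontal subrectangles. Suppose it contains a nondegenerate vertical segment $I$. The successive images of $I$ are vertical segments.

Choose $m$ such that every vertical segment is a union of $m$ arcs so short that condition 2 applies to each, with $\varepsilon\le\delta_0$. Among any $m+1$ points of $I$, some two, $z\ne z'$, have images in a common short arc infinitely often. Then $d(\varphi_tz,o(z'))\le\delta_0$ for all $t\in\mathbb R$. So $o(z)=o(z')$ by Lemma 2.1(b), a contradiction.

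For each $n$, the subrectangles determined by the first $n$ letters tile the initial rectangle. Hence each horizontal segment comes from one or two words, and only countably many come from two.

(b) Let $w$ be a word whose path is not eventually periodic, and let $(z_n)$ follow it. We claim that $z_n\in\operatorname{int}S_n$ for all large $n$.

If $z_n$ is on a horizontal side of $S_n$, then $z_{n+1}$ is on a horizontal side of a rectangle. Such a side belongs to exactly one strip and is mapped into another such side. There are finitely many sides in $M$, so the path would be eventually periodic.

If $z_{n+1}$ is on a vertical side of its rectangle, that side belongs to exactly one $S'_e$. It therefore determines the preceding edge, and a vertical side containing $z_n$. If this happens infinitely often, the sides $\sigma_n$ in $M$ satisfy $\sigma_n=u(\sigma_{n+1})$ for all $n$, where $u$ is a self-map of a finite set. Such a sequence is periodic, and the path would be periodic too. This proves the claim.

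It follows that the orbit is non-singular. Moreover, from some time on it meets the rectangles only at the points $z_n$, and each of these lies in only one strip. So every word followed by this orbit has a common tail with $w$.

Now suppose $w$ is a code of $L$. For each code $w'$ of $L$, let $B(w')$ be the intersection of $L$ with the box over the first letter of $w'$. These compact sets form a locally finite cover of $L$, and every orbit meeting $B(w')$ follows $w'$.

Let $B_1$ be the union of the $B(w')$ for which $w'$ has a common tail with $w$, and let $B_2$ be the union of the others. Both are closed. They are disjoint by the argument above, applied to the codes defining $B_1$. Since $L$ is connected, $B_2$ is empty. This proves both assertions. ∎

Call a leaf *exceptional* if it has an eventually periodic code. There are only countably many exceptional leaves.

Let $J_k$ be the central vertical segment of $R_k$. By Lemma 4.1(a), coding defines a continuous surjection $\pi_k:\Omega_k\to J_k$. It is at most two-to-one, and it is injective outside a countable set.

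### 4.2. Choosing the potential

Let $F\in\mathcal T$. Lift $\omega\in\Omega$ to a word, and let $y_n$ be the point where its leaf meets the central vertical segment of the $n$-th rectangle. Put $\Phi(\omega)=b(y_0,y_1)$.

By Lemma 3.2, $\Phi$ is continuous. Its $n$-th Birkhoff sum under the shift is $\Phi^{(n)}(\omega)=b(y_0,y_n)$. Also, $b$ is bounded on pairs of points in a common horizontal segment. So for any $(z_n)$ following the word,
$$\Big|\Phi^{(n)}(\omega)-\int_{z_0}^{z_n}F\,dt\Big|\le \mathrm{const}(F),\tag{2}$$
where the integral is taken along the orbit.

A *class* is a strongly connected component of the graph that contains a cycle. A class is *closed* if no edge leaves it. Every vertex has a path to a closed class.

For a class $C$, let $\Lambda_C\subset M$ be the compact union of the orbits following bi-infinite paths in $C$. Different sets $\Lambda_C$ may intersect. Define the pressure
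$$\operatorname{Pr}_C(F)=\lim_{n\to\infty}\frac1n\log\sum_we^{-\Phi^{(n)}(\omega_w)} .$$
Here $w$ ranges over the paths of length $n$ in $C$, and $\omega_w\in\Omega$ is any path beginning with $w$. By uniform continuity, changing $\omega_w$ changes $\Phi^{(n)}$ by $o(n)$, uniformly in $w$. The limit exists by subadditivity, on choosing $\omega_w$ to maximize each term.

Choose each $\omega_w$ inside $C$ and apply (2) to orbits in $\Lambda_C$. With $Q=(1+\log\#\{\text{edges}\})/r_{\min}$, this gives
$$|\operatorname{Pr}_C(F)-\operatorname{Pr}_C(F')|\le r_{\max}\max_{\Lambda_C}|F-F'|,\tag{3}$$
$$F\ge Q\text{ on }\Lambda_C\ \Longrightarrow\ \operatorname{Pr}_C(F)<0.\tag{4}$$

**Lemma 4.2.** *Let $C$ be a closed class. There is a compact set $K_C\subset\Lambda_C$, disjoint from $\Gamma$ and from every $\Lambda_{C'}$ with $C'\neq C$, such that $\operatorname{Pr}_C(F)>0$ whenever $F\in\mathcal T$ vanishes on $K_C$.*

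*Proof.* Some vertex of $C$ has two outgoing edges. Otherwise every rectangle of $C$ would be a single strip, contradicting Lemma 4.1(a). Hence there are four distinct loops $w_{ij}$, $i,j\in\{0,1\}$, of a common length $m$, based at one vertex of $C$.

Consider the bi-infinite concatenations of loops $w_{i_nj_n}$, where $(i_n)$ is arbitrary and $(j_n)$ belongs to the Thue–Morse subshift. The only property of this subshift that we need is that none of its sequences is eventually periodic. Let $K_C$ be the compact union of the orbits following these concatenations.

None of the concatenations is eventually periodic. So, by Lemma 4.1(b), an orbit in $K_C$ is non-singular and cannot follow a path in another class.

If $F$ vanishes on $K_C$, then (2) gives at least $2^n$ paths of length $mn$ whose terms in the pressure sum are bounded below. Thus $\operatorname{Pr}_C(F)\ge(\log2)/m$. ∎

**Proposition 4.3.** *For every sufficiently large $\ell$ there is a strictly positive $F\in\mathcal T$ such that:*

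* *$\operatorname{Pr}_C(F)=0$ for every closed class $C$;*
* *$\operatorname{Pr}_C(F)<0$ for every other class $C$;*
* *$\int_\gamma F\,dt=\ell$ for every singular orbit $\gamma$.*

*Proof.* We use (1) repeatedly. For each closed class $C$, choose $F_C\in\mathcal T$ that exceeds $Q$ on $K_C$ and vanishes on $\Gamma$ and on every other $\Lambda_{C'}$. Let $W_C=\{F_C>Q\}$.

Choose $F_*\in\mathcal T$ that vanishes on all the $K_C$ and is at least $Q$ outside $\bigcup W_C$. By adding functions supported near single points of $\Gamma$, we can arrange that $\int_\gamma F_*\,dt=\ell$ for all singular $\gamma$, for any large $\ell$. Consider
$$F=F_*+\sum_{C\text{ closed}}s_CF_C,\qquad 0\le s_C\le1 .$$

By (4), every non-closed class has negative pressure. By (3), the pressure of a closed class $C$ depends only on $s_C$, and does so continuously. It is positive at $s_C=0$ by Lemma 4.2, and negative at $s_C=1$ by (4). Choose $s_C\in(0,1)$ where it vanishes. Then $F>0$ everywhere. ∎

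Fix such an $F$, with its associated $b$ and $\Phi$.

### 4.3. The measures

**Lemma 4.4.** *There is a finite non-atomic measure $\nu$ of full support on $\Omega$ such that, for every edge $e:k\to l$ and every Borel set $E\subset\Omega_l$,*
$$\nu(eE)=\int_E\exp(-\Phi(e\omega))\,d\nu(\omega).\tag{5}$$

*Proof.* Let $C$ be a closed class. On continuous functions on $\bigcup_{k\in C}\Omega_k$, consider the positive operator
$$\mathcal Lu(\omega)=\sum_e\exp(-\Phi(e\omega))\,u(e\omega),$$
where $e$ ranges over the edges of $C$ that can precede $\omega$. Its spectral radius is $\lim\|\mathcal L^n1\|^{1/n}=\exp\operatorname{Pr}_C(F)=1$.

For a positive operator on the continuous functions on a compact space, the spectral radius is an eigenvalue of the adjoint, with a positive eigenmeasure [KR]. This defines $\nu$ on the paths starting in closed classes, and (5) holds there. By strong connectivity, $\nu(\Omega_l)>0$ for every $l$ in a closed class.

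Now consider the finite paths $w$ of positive length whose last vertex $l$, and no earlier vertex, belongs to a closed class. The sets $w\Omega_l$ are disjoint. On them define
$$\nu(wE)=\int_E\exp(-\Phi^{(|w|)}(w\omega))\,d\nu(\omega).$$
Give measure zero to the set of paths that never enter a closed class. Then (5) holds for all edges. Every cylinder has positive measure, since every vertex leads to a closed class.

Each such $w$ is a concatenation of at most $|V|$ paths inside non-closed classes and at most $|V|$ further edges. In a non-closed class, the sum of $\sup\exp(-\Phi^{(|v|)})$ over all finite paths $v$ converges, because the pressure is negative; here the supremum is over the cylinder of $v$. Hence $\nu$ is finite.

Finally, (5) gives $\nu(\{\omega\})\le\exp(-\Phi^{(n)}(\omega))\,\nu(\Omega)$. This tends to zero by (2), since $F>0$. ∎

A *u-arc* is a compact arc in $\widetilde M$ that projects injectively into an unstable leaf of $\mathcal O$. It may pass through a singular orbit. By (O), it meets each stable leaf at most once. We define *s-arcs* symmetrically.

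**Proposition 4.5.** *There is a $G$-invariant family of finite non-atomic measures $\mu_\tau$ of full support, one on each u-arc $\tau$, with the following property. If $E\subset\tau$ is Borel and $h:E\to\tau'$ sends each point to a point of its own stable leaf, then*
$$\mu_{\tau'}(hE)=\int_Ee^{b(p,hp)}\,d\mu_\tau(p).\tag{6}$$

*Proof.* By the cocycle identity, property (6) is preserved under composition and inversion of the maps $h$.

Give each lift of $J_k$ the measure $(\pi_k)_*(\nu|_{\Omega_k})$. It is non-atomic and has full support. Since countable sets are null, (5) says precisely that (6) holds for the transition given by one letter. So (6) holds along every finite word.

Let $J,J'$ be any two lifted central segments, and let $h:E\to J'$ be as in the statement, with $E\subset J$. Discard the countably many points on exceptional leaves. By Lemma 4.1(b), the rest of $E$ is a countable disjoint union of Borel sets, on each of which two fixed finite words lead from $J$ and from $J'$ to a common central segment. Thus (6) holds on each piece, and hence on $E$.

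An arbitrary u-arc $\tau$ is covered by finitely many lifted boxes. Partition it into Borel sets, each contained in one box. On the part of $\tau$ in a box, flow back to the base and slide horizontally to the central segment. This is a continuous injection $h$, and $b(p,hp)$ is bounded by Lemma 3.2. Define $\mu_\tau$ on each piece by requiring (6).

The resulting measure is finite and non-atomic. Every subarc of $\tau$ contains a smaller subarc lying in one box, and this maps onto a nondegenerate interval. So $\mu_\tau$ has full support.

Formula (6) for general arcs follows from the case of central segments. Taking $\tau'=\tau$ shows that $\mu_\tau$ is independent of the choices, which gives $G$-invariance. ∎

From now on write $F^u,b^u,\mu^u$ for these objects. Apply §§3–4 to the reversed flow, with the same large $\ell$. This gives a function $F^s>0$, a cocycle $b^s$ along unstable leaves, and measures $\mu^s$ on s-arcs. They satisfy the analogue of (6), and
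$$b^s(p,\varphi_tp)=-\int_0^tF^s(\varphi_up)\,du,\qquad\int_\gamma F^s\,dt=\ell\quad(\gamma\subset\Gamma).$$

## 5. A $C^1$ model

**Proposition 5.1.** *After a time change and a conjugacy that preserves $\Gamma$ and is arbitrarily close to the identity, $\varphi$ becomes a flow $\psi$ with the following properties.*

*(a) It is standard near $\Gamma$ and is generated on $M^*$ by a $C^1$ vector field $X$. Its stable and unstable foliations are $C^1$ on $M^*$, and in the models they are the standard ones.*

*(b) The normal bundle $\mathcal N=TM^*/\mathbb RX$ has a continuous invariant splitting $\mathcal N^s\oplus\mathcal N^u$. This splitting is orthogonal for a continuous inner product that is uniformly equivalent to the one induced by an admissible metric. For some $\lambda>0$ and all $t\ge0$, the flow $A^t$ induced on $\mathcal N$ satisfies*
$$|A^tv|\le e^{-\lambda t}|v|\ \text{ on }\mathcal N^s,\qquad|A^tv|\ge e^{\lambda t}|v|\ \text{ on }\mathcal N^u .$$

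*Proof.* **Step 1: mating the two families of measures.** Let $\mathcal O^*$ be the set of non-singular points of $\mathcal O$. Take a small product rectangle in $\mathcal O^*$. Lift one vertical segment to a u-arc $\tau$, and one horizontal segment to an s-arc $\sigma$.

For $z$ in the rectangle, let $y(z)$ be the $\mu^u_\tau$-measure of the part of $\tau$ below the stable leaf of $z$. Define $x(z)$ in the same way from $\mu^s_\sigma$. The measures are non-atomic and have full support, so $(x,y)$ is a chart.

Changes of charts have the local form $(x,y)\mapsto(\xi(x),\eta(y))$. By (6), $\xi$ and $\eta$ are primitives of functions $\pm e^{b^s}$ and $\pm e^{b^u}$. These functions are continuous by Lemma 3.2. We obtain a $G$-invariant $C^1$ structure on $\mathcal O^*$.

Let $p\in\widetilde M$ lie over the chart, and let $v\in T_{o(p)}\mathcal O^*$. Let $q^u\in\tau$ lie on the stable leaf of $p$, and let $q^s\in\sigma$ lie on its unstable leaf. Put
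$$|v|_p^2=e^{2b^s(q^s,p)}dx(v)^2+e^{2b^u(q^u,p)}dy(v)^2.\tag{7}$$
This norm is independent of the chart by (6). It is $G$-invariant and continuous in $p$. Replacing $p$ by $\varphi_tp$ multiplies the norms of stable and unstable vectors respectively by
$$\exp\Big(-\int_0^tF^s(\varphi_up)\,du\Big)\quad\text{and}\quad\exp\Big(\int_0^tF^u(\varphi_up)\,du\Big).\tag{8}$$

**Step 2: time coordinates.** Let $F>0$ be any finite sum of periodized bumps, tame or not. On $\widetilde M$, write $F=\sum_\alpha f_\alpha$, a locally finite sum of translates of bumps. Put $H_\alpha(p)=\int_0^\infty f_\alpha(\varphi_tp)\,dt$, and let $a_\alpha$ be the corresponding translate of the function $a$. Outside $\operatorname{supp}f_\alpha$, the function $H_\alpha$ is locally equal either to $0$ or to $a_\alpha\circ o$.

A *clock for $F$* on a small open set is a function $\Theta=-\sum_{\alpha\in I}H_\alpha$, where $I$ is finite and includes every $\alpha$ whose support meets that set. Its derivative along $\varphi$ is $F$. Two clocks differ locally by a finite sum of functions $\pm a_\alpha\circ o$.

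Choose such a function $F^0>0$ for which all the functions $a$ are $C^1$ on $\mathcal O^*$. After scaling it down and adding bumps near $\Gamma$, we may assume that $\int_\gamma F^0\,dt=\ell$ for every singular orbit.

The charts $(x\circ o,\,y\circ o,\,\Theta)$, with $\Theta$ a clock for $F^0$, form a $G$-invariant $C^1$ atlas. They define a $C^1$ structure on $M^*$. Let $\psi$ be the time change of $\varphi$ whose time element is $F^0dt$. In these charts $\psi$ is translation in the last coordinate, so it is a $C^1$ flow with $C^1$ foliations.

By (8), the inequalities in (b) hold for the norm (7), with $\lambda=\min_M\min(F^s/F^0,F^u/F^0)$.

**Step 3: singular orbits.** Let $\tilde\gamma$ be a lift of a singular orbit $\gamma$ with $n$ prongs. Let $g$ be the generator of its stabilizer that translates it forward.

The functions $a_\alpha$ are constant near singular points. So, in a thin tube around $\gamma$, finitely many clocks for $F$ covering the tube differ by locally constant functions. After adding constants, they glue on the lifted tube to a function $\Theta_F$. Its derivative along $\varphi$ is $F$, and
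$$\Theta_F\circ g=\Theta_F+\ell\qquad\text{for }F=F^u,F^s,F^0 .$$

The level set $\{\Theta_{F^u}=0\}$ is a local section. Let $\tau$ be the union of its unstable prongs. For $z\in\mathcal O$ close to the singular point, let $|y|(z)$ be the $\mu^u$-measure of the arc of $\tau$ between $\tilde\gamma$ and the stable leaf of $z$. Define $|x|$ in the same way, using the stable prongs of $\{\Theta_{F^s}=0\}$.

These functions identify a neighbourhood of the singular point, quadrant by quadrant, with a neighbourhood of the vertex of $\Delta_n$. Off the vertex, this identification is a $C^1$ diffeomorphism. This follows as in Step 1, by applying (6) to the arcs formed by two adjacent prongs.

The integral of $F^u$ along orbit segments from $\tau$ to $g\tau$ is exactly $\ell$. So (6) and $G$-invariance give $|y|\circ g=e^{-\ell}|y|$ near the singular point. Similarly, $|x|\circ g=e^{\ell}|x|$.

Put $\theta=\Theta_{F^0}$ and use the coordinates $(e^{-\theta}x,\ e^{\theta}y,\ \theta)$. In them, $g$ acts by an isometry of $\Delta_n$ combined with translation by $\ell$, and $\psi$ is the model flow.

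By Lemma 3.2, applied in each quadrant, the exponents in (7) are bounded on a compact fundamental piece of the tube. So the norm (7) is uniformly equivalent to the model norm on $\mathcal N$.

**Step 4: a $C^1$ generator.** By Whitney's smoothing theorem in its relative form [Hi, Chapter 2], our $C^1$ structure on $M^*$ contains a $C^\infty$ structure that agrees with the models near $\Gamma$.

A homeomorphism between smooth 3-manifolds can be approximated by diffeomorphisms in the fine $C^0$ topology [Moi, Mu]. Apply this to the identity of $M^*$, from the new structure to the original one, with error tending to zero at $\Gamma$. The diffeomorphism extends by the identity on $\Gamma$. After conjugating by it, we may work in the original smooth structure of $M$.

The generator $X$ of $\psi$ is so far only continuous outside the models. We use Hart's averaging argument [Ha]. Let $\iota:M\to\mathbb R^m$ be a smooth embedding, and let $\operatorname{pr}$ be the projection of a tubular neighbourhood onto $M$. Let $\chi$ be a smooth function that equals $1$ near $\Gamma$ and is supported in the model neighbourhoods. Set
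$$\iota_\varepsilon=\chi\,\iota+(1-\chi)\frac1\varepsilon\int_0^\varepsilon\iota\circ\psi_t\,dt .$$

Then $\iota_\varepsilon\to\iota$ in $C^1$. The derivative of the integral along $X$ is $\iota\circ\psi_\varepsilon-\iota$, and $X$ is smooth in the models. So $X\iota_\varepsilon$ is $C^1$ on $M^*$.

For small $\varepsilon$, the map $h=\operatorname{pr}\circ\iota_\varepsilon$ is a $C^1$ diffeomorphism close to the identity and equal to it near $\Gamma$. The vector field
$$h_*X=\big(D\!\operatorname{pr}(\iota_\varepsilon)\cdot X\iota_\varepsilon\big)\circ h^{-1}$$
is $C^1$ on $M^*$. Conjugating by $h$ completes the proof. ∎

## 6. From $C^1$ to $C^\infty$

Let $X$ and $\psi$ be as in Proposition 5.1. Let $N=\{|x|,|y|\le c\}$ be a union of small closed tubes inside the model neighbourhoods. We can approximate $X$ in the $C^1$ topology by $C^\infty$ vector fields $Y$ that equal $X$ on $N$. Theorems A and B therefore follow from the next proposition. When $\Gamma=\emptyset$, it is the classical structural stability theorem.

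**Proposition 6.1.** *If such a $Y$ is close enough to $X$, then its flow $\psi^Y$ is a smooth pseudo-Anosov flow. It is orbit equivalent to $\psi$, by a homeomorphism that tends to the identity as $Y\to X$.*

*Proof.* Fix an admissible metric that is the model metric on $N$. Fix a smooth plane field transverse to $X$ and equal to $\ker d\theta$ on $N$. Identify it with the normal bundles of both $X$ and $Y$, and denote it by $\mathcal N$.

**Hyperbolicity.** The time-one maps induced on $\mathcal N$ by the two flows coincide near $\Gamma$. By compactness, they are uniformly close elsewhere. The cone criterion therefore gives a continuous uniformly hyperbolic splitting of $\mathcal N$ for $Y$.

On the plane spanned by $Y$ and the unstable normal line, $D\psi_1^Y$ is triangular. It preserves $Y$, it uniformly expands the quotient, and its off-diagonal term is bounded. Summing a geometric series gives a unique invariant line field in this plane whose angle with $Y$ is bounded below. It is continuous and uniformly expanded, and by uniqueness it is invariant under the whole flow. This is $E^u$. The construction of $E^s$ is symmetric.

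**An invariant section.** Let $c_1=c/1000$ and $N_1=\{|x|,|y|\le c_1\}$. Fix $r$ much smaller than $c_1$. For $p\in M^*$, $|t|\le2$, and $v\in\mathcal N_p$ with $|v|\le r$, we define a vector $\Pi_p^t(v)\in\mathcal N_{\psi_tp}$ and a time $s(p,v,t)$ close to $t$.

* If $p\notin N_1$, use the implicit function theorem to solve
$$\exp_{\psi_tp}\big(\Pi_p^t(v)\big)=\psi^Y_{s(p,v,t)}(\exp_pv).\tag{9}$$
* If $p\in N_1\setminus\Gamma$, put $\Pi^t_p(v_x,v_y)=(e^{-t}v_x,e^tv_y)$ and $s=t$.

For small $r$, the two prescriptions agree wherever $e^{-4}c_1\le\max(|x|,|y|)\le e^4c_1$. Hence $\Pi$ and $s$ are continuous. Also,
$$\Pi^{t'}_{\psi_tp}\circ\Pi^t_p=\Pi_p^{t+t'}$$
for $|t|,|t'|\le1$ and uniformly small vectors, and the times $s$ add accordingly.

If $r$ is small and $Y$ is close to $X$, then $\Pi_p^1-A^1_p$ has uniformly small Lipschitz constant. Moreover, $\sup_p|\Pi_p^1(0)|\to0$ as $Y\to X$.

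By Proposition 5.1(b), the operator $(v_n)\mapsto(v_{n+1}-A^1v_n)$ on bounded sequences along an orbit has a uniformly bounded inverse. The contraction principle gives a unique sequence $v_n\in\mathcal N_{\psi_np}$, $n\in\mathbb Z$, with
$$|v_n|\le r,\qquad v_{n+1}=\Pi^1_{\psi_np}(v_n).$$
Put $v(p)=v_0$. The same contraction acts on bounded continuous sections, so $v$ is continuous. Its supremum norm $\|v\|$, in the admissible metric, tends to zero as $Y\to X$. By uniqueness,
$$v(\psi_tp)=\Pi^t_p(v(p))\qquad(|t|\le1).\tag{10}$$

**The section respects the quadrants.** We must check that $\exp_pv(p)$ is defined when $p$ is arbitrarily close to $\Gamma$. Let $p\in N_1\setminus\Gamma$.

If $y(p)\ne0$, follow the orbit forward until $|y|=c_1$. It stays in $N_1$ until then, and by (10) the ratio $v_y/y$ is constant. If $y(p)=0$, the forward orbit stays in $N_1$ forever, and boundedness of $v$ forces $v_y(p)=0$. The same argument applies to $x$ in backward time. Therefore
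$$|v_x(p)|\le\frac{\|v\|}{c_1}|x(p)|,\qquad|v_y(p)|\le\frac{\|v\|}{c_1}|y(p)| .$$

When $\|v\|\le c_1/2$, the segment from $p$ to $p+v(p)$ thus stays in a closed quadrant and avoids $\Gamma$. So $h_0(p)=\exp_pv(p)$ is defined on all of $M^*$, and (9) holds for $v=v(p)$ everywhere. The map $h_0$ extends continuously by the identity on $\Gamma$. It satisfies
$$h_0(\psi_tp)=\psi^Y_{\alpha(p,t)}h_0(p),$$
where $\alpha$ is the continuous additive cocycle that equals $s(p,v(p),t)$ for $|t|\le1$, and equals $t$ on $\Gamma$. As $Y\to X$, we have $h_0\to\mathrm{id}$, and $\alpha(p,t)\to t$ uniformly for $|t|\le1$.

**Making the map injective.** Put
$$\zeta(p)=\int_0^1\big(\alpha(p,u)-u\big)\,du,\qquad h(p)=\psi^Y_{\zeta(p)}h_0(p).$$
Then $h\to\mathrm{id}$ as $Y\to X$, and $h(\psi_tp)=\psi^Y_{\bar\alpha(p,t)}h(p)$, where
$$\bar\alpha(p,t)=\int_0^1\big(\alpha(p,t+u)-\alpha(p,u)\big)\,du,\qquad\partial_t\bar\alpha(p,t)=\alpha(\psi_tp,1)\in[\tfrac12,2].$$
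In particular, each $\bar\alpha(p,\cdot)$ is an increasing homeomorphism of $\mathbb R$ fixing $0$.

Fix $\varepsilon>0$ such that no $Y$ close to $X$ has a periodic orbit of period at most $2\varepsilon$. Let $\delta$ be given by (E) for $\psi$ and this $\varepsilon$. Take $Y$ so close to $X$ that $h$ moves points by at most $\delta/2$.

Suppose $h(p)=h(q)$. Then the $\psi$-orbits of $p$ and $q$ are $\delta$-close under the reparametrization $\bar\alpha(q,\cdot)^{-1}\circ\bar\alpha(p,\cdot)$. Hence $q=\psi_tp$ with $|t|\le\varepsilon$. It follows that $\psi^Y_{\bar\alpha(p,t)}$ fixes $h(p)$, with $|\bar\alpha(p,t)|\le2\varepsilon$. So $\bar\alpha(p,t)=0$, and $p=q$.

Thus $h$ is injective. By invariance of domain, it is a homeomorphism of the closed connected manifold $M$. It maps oriented orbits of $\psi$ onto oriented orbits of $\psi^Y$. ∎

This completes the proof of Theorems A and B.

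## References

[AT] I. Agol, C. C. Tsang, *Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications*, Algebr. Geom. Topol. 24 (2024).

[As] M. Asaoka, *On invariant volumes of codimension-one Anosov flows*, Invent. Math. 174 (2008).

[BM] T. Barthelmé, K. Mann, *Pseudo-Anosov flows: a plane approach*, arXiv:2509.15375.

[BI] F. Béguin, I. Iakovoglou, *From Markovian actions to Anosov flows*, arXiv:2607.25604.

[BY] F. Béguin, B. Yu, *A uniqueness theorem for transitive Anosov flows obtained by gluing hyperbolic plugs*, arXiv:1905.08989.

[BW] R. Bowen, P. Walters, *Expansive one-parameter flows*, J. Differential Equations 12 (1972).

[Ca] E. Cawley, *The Teichmüller space of an Anosov diffeomorphism of $T^2$*, Invent. Math. 112 (1993).

[Fa] A. Fathi, *Expansiveness, hyperbolicity and Hausdorff dimension*, Comm. Math. Phys. 126 (1989).

[GK] M. Gerber, A. Katok, *Smooth models of Thurston's pseudo-Anosov maps*, Ann. Sci. École Norm. Sup. 15 (1982).

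[GS] R. Gu, Y. Shi, *The Teichmüller space of a 3-dimensional Anosov flow*, arXiv:2602.04249.

[Ha] D. Hart, *On the smoothness of generators*, Topology 22 (1983).

[Hi] M. Hirsch, *Differential Topology*, Springer, 1976.

[I1] I. Iakovoglou, *Markov partitions for non-transitive expansive flows*, 2024.

[I2] I. Iakovoglou, *Markovian families for pseudo-Anosov flows*, arXiv:2509.19530.

[IM] T. Inaba, S. Matsumoto, *Nonsingular expansive flows on 3-manifolds and foliations with circle prong singularities*, Japan. J. Math. 16 (1990).

[Ke] J. Kelley, *General Topology*, Van Nostrand, 1955.

[KR] M. Krein, M. Rutman, *Linear operators leaving invariant a cone in a Banach space*, Uspekhi Mat. Nauk 3 (1948).

[MT] K. Mann, S. Taylor, *A characterization of pseudo-Anosov orbit spaces via bifoliated planes*, arXiv:2606.16588.

[Moi] E. Moise, *Affine structures in 3-manifolds V*, Ann. of Math. 56 (1952).

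[Mos] J. Moser, *On a theorem of Anosov*, J. Differential Equations 5 (1969).

[Mu] J. Munkres, *Obstructions to the smoothing of piecewise-differentiable homeomorphisms*, Ann. of Math. 72 (1960).

[Pa] M. Paternain, *Expansive flows and the fundamental group*, Bol. Soc. Brasil. Mat. 24 (1993).

[Sh] M. Shannon, *Hyperbolic models of transitive topologically Anosov flows in dimension three*, arXiv:2108.12000.
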